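\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[lem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\mut}{\mu_\ell^{\otimes 2}}

\title{The mod $\ell$ cohomology of $\mathrm{SL}_2(\mathbb{Q})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every prime $\ell\geq 5$ we determine the ring
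$H^*(\mathrm{SL}_2(\mathbb{Q}),\mathbb{Z}/\ell)$ in all degrees, by generators and
relations, and we do the same for every semilocal subring of $\mathbb{Q}$. The generators
come from the completions of $\mathbb{Q}$, and the relations are governed by Galois
cohomology. It follows that the mod $\ell$ homology of $\mathrm{SL}_2(\mathbb{Q})$ embeds in
that of the adelic group. The main ingredient is a congruence subgroup property in all
homological degrees, which we prove using the reduction of Shimura curves.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The rational homology of the discrete group $\SL_2(\Q)$ is that of a $2$-sphere
(\cite{BFG}, \cite{BY}), so the interest of its homology lies in the torsion. Moore
\cite{Moore} showed that $H_2(\SL_2(\Q),\Z)\cong\Z\oplus\bigoplus_p\F_p^\times$. The third
homology was singled out by Sah \cite{Sah} as a basic unknown group. Hutchinson
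\cite{HutQ} calculated it over $\Z[\frac12]$ by means of refined Bloch groups: it is the sum
of $K_3^{\mathrm{ind}}(\Q)$ and of the scissors congruence groups of the fields $\F_p$.
Cuitun Coronado and Hutchinson \cite{CH} then defined refined Bloch groups of arbitrary
commutative rings, with the homology of $\SL_2$ of local rings and of subrings of $\Q$ in view.
For recent developments see \cite{APRV}, \cite{HutF2} and \cite{TP}.

These methods stop at degree $3$. The full cohomology is known for $\SL_2(\Z[\frac1p])$
(\cite{AN}), but to our knowledge no group $H_n(\SL_2(\Q),\Z/\ell)$ with $n\geq4$ has been
determined. In this article we determine all of them, for every prime $\ell\geq 5$.

Call a prime $q$ \emph{special} if $q\equiv\pm1\pmod\ell$. For each prime
$p\equiv1\pmod\ell$ there is a nonzero class $\eta_p\in H^1(\Q,\mut)$, unique up to a scalar,
which is unramified outside $p$ and $\ell$ (Lemma \ref{lem:galois}). For special $q\neq p$, let
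$\lambda_{pq}$ be its value in $H^1(\F_q,\mut)\cong\F_\ell$. Put $\lambda_{pq}=0$ if
$p\equiv-1\pmod \ell$ or $p=q$. Given a finite set $L$ of special primes, let $Q_L$ be the
graded-commutative $\F_\ell$-algebra with generators $t_q,z_q$ ($q\in L$), of degrees
\[
\deg t_q=3,\qquad
\deg z_q=\begin{cases}2,& q\equiv 1\pmod\ell,\\ 4,& q\equiv-1\pmod\ell,\end{cases}
\]
and with relations
\[
z_q^2=z_qt_q=0,\qquad
z_q\sum_{p\in L}\lambda_{pq}t_p=t_q\sum_{p\in L}\lambda_{pq}t_p=0\qquad(q\in L).
\]
Other choices in the definition of $\lambda_{pq}$ merely rescale generators and relations.
For $L\subset L'$, sending the new generators to $0$ gives a surjection $Q_{L'}\to Q_L$.

\begin{thm}\label{thm:main}
Let $\ell\geq5$ be a prime. Let $A$ be a subring of $\Q$ in which all but finitely many
primes are units; for example, $A=\Q$ or $A=\Z_{(p)}$. There is an isomorphism of graded rings
\[
H^*(\SL_2(A),\F_\ell)\cong \F_\ell[e]/(e^2)\otimes\varprojlim_L Q_L ,
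\]
where $e$ is the Euler class, of degree $2$, and $L$ runs over the finite sets of special
primes which are units in $A$.
\end{thm}

The class $e$ is restricted from $\SL_2(\R)$, and $z_q,t_q$ are restricted from $\SL_2(\Q_q)$.
So the theorem contains a Hasse principle in all degrees (Corollary \ref{cor:hasse}).

Section \ref{sec:systems} expresses the cohomology of $S$-arithmetic subgroups of $\SL_2(\Q)$
through that of modular curves, and section \ref{sec:review} recalls the facts that we need about
Shimura curves. In section \ref{sec:vanish} we show that, once enough primes are inverted,
the cohomology does not change on adding level $\Gamma_0(3)$. The proof is an infinite descent
on the degree, which alternates between definite and indefinite quaternion algebras.
In section \ref{sec:euler} we deduce that multiplication by $e$ has kernel equal to its image.
We also show that $e$ annihilates the part of the cohomology of level $q$ on which unipotent
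matrices act nontrivially. Together these facts give the congruence subgroup property,
Theorem \ref{thm:csp}. Section \ref{sec:em} converts this into a spectral sequence,
section \ref{sec:ident} finds the relations, and section \ref{sec:ring} completes the proof.
Section \ref{sec:exa} contains some consequences.

Several ideas come from earlier work. The link between Ihara's lemma and the homology of
$S$-arithmetic groups is due to Serre in degree $1$, and was developed in higher degrees by
Calegari and Venkatesh \cite{CV}. The comparison of Shimura curves through their bad fibres is
due to Ribet \cite{Ribet}, and was iterated by Bertolini and Darmon \cite{BD}. The first half of
Lemma \ref{lem:forms} is Mazur's argument \cite{Mazur}, as adapted by Ribet and Yoo \cite{Yoo}.
Proposition \ref{prop:kill} was suggested by the Hodge--Tate period map \cite{Scholze}. The use of
auxiliary primes in Lemma \ref{lem:tor} resembles that in \cite{Pos}.

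The method requires primes $p$ with $p\not\equiv0,\pm1\pmod\ell$. The cases $\ell=2$ and $\ell=3$
therefore remain open.

\subsection{Notation and conventions}
Fix a prime $\ell\geq5$. Homology and cohomology have coefficients in $\Lambda:=\F_\ell$ unless
otherwise indicated. A prime $p$ is \emph{banal} if $\ell\nmid p(p^2-1)$. Thus $2$ and $3$ are
banal, and every prime other than $\ell$ is banal or special. A set $S$ is \emph{large} if it
consists of banal primes $p\geq5$ and contains all but finitely many of them.

For a set of primes $S$, we let $\Z[1/S]$ be the ring obtained by inverting its members. For $N$
prime to $S$, $\Gamma_0(N,S)$ is the group of matrices in $\SL_2(\Z[1/S])$ which are upper
triangular modulo $N$. We omit Tate twists except when we use a Frobenius action.

\section{The complexes $C_S$ and the groups $\Gamma_0(N,S)$}\label{sec:systems}

Let $S$ be a set of primes. An \emph{$S$-system} $F$ consists of finite-dimensional
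$\Lambda$-vector spaces $F(d)$, one for each squarefree product $d$ of primes in $S$, together with
maps $\alpha_p,\beta_p:F(d)\to F(dp)$ for $p\in S$, $p\nmid d$. The maps attached to distinct
primes are required to commute.

Let $S_0\subset S$ be finite. To a face of the cube $[0,1]^{S_0}$ attach $F(d)$, where $d$ is the
product of the primes whose coordinates vary on that face. Attach $\alpha_p$ and $\beta_p$ to
the inclusions of the ends $0$ and $1$ of the $p$-th interval. Let $C_{S_0}(F)$ be the cellular
cochain complex of the cube with these coefficients. Setting the new coordinates equal to $0$
gives a restriction map $C_{S_1}(F)\to C_{S_0}(F)$ for $S_0\subset S_1$. We define
\[
H^n_S(F):=\varprojlim_{S_0}H^n(C_{S_0}(F)),
\]
and call $F$ \emph{acyclic} if these groups all vanish. Inverse limits of finite-dimensional
spaces are exact, so a short exact sequence of systems yields a long exact sequence.

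\begin{lem}\label{lem:shift}
Let $p\in S$ and $S'=S\setminus\{p\}$. Suppose that the map of $S'$-systems
$\alpha_p-\beta_p:F(d)^2\to F(dp)$ is injective, with cokernel $W$. Then
$H^n_S(F)\cong H^{n-1}_{S'}(W)$ for all $n$.
\end{lem}
\begin{proof}
For finite $S_0\subset S'$, the complex $C_{S_0\cup\{p\}}(F)$ is the total complex of $C_{S_0}$
applied to $\alpha_p-\beta_p$.
\end{proof}

If $p\notin S$ and $p\nmid N$, the action on the tree of $\SL_2(\Q_p)$ gives
\begin{equation}\label{eq:amalgam}
\Gamma_0(N,S\cup\{p\})=\Gamma_0(N,S)*_{\Gamma_0(Np,S)}\Gamma_0(N,S)',
\end{equation}
where the second factor is the conjugate of the first by a diagonal matrix of determinant $p$
(\cite[II.1.4]{Serre}). Likewise, for finite $S_0$, the group $\Gamma_0(N,S_0)$ acts on a product
of trees with a cube as fundamental domain, and the stabilizers of the faces are conjugates of the
classical groups $\Gamma_0(Nd)$. These have the cohomology of the modular curves $Y_0(Nd)$.
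Passing to the limit over $S_0$, we obtain a spectral sequence
\begin{equation}\label{eq:ss}
H^a_S\bigl(d\mapsto H^b(Y_0(Nd))\bigr)\Longrightarrow H^{a+b}(\Gamma_0(N,S)),
\end{equation}
in which $\alpha_p,\beta_p$ are the pullbacks along the two degeneracy maps.

Let $\mathrm{Cusp}(N)$ be the vector space with basis the cusps of $X_0(N)$. The exact sequence
\begin{equation}\label{eq:cusps}
0\to H^1(X_0(N))\to H^1(Y_0(N))\to \mathrm{Cusp}(N)\to H^2(X_0(N))\to0
\end{equation}
is compatible with $\alpha_p,\beta_p$, which act on the third term by pullback of divisors.

\begin{lem}\label{lem:cusps}
If $N$ is squarefree and $S$ is large and prime to $N$, then $d\mapsto\mathrm{Cusp}(Nd)$ is acyclic.
\end{lem}
\begin{proof}
Let $p\in S$. A cusp $c$ of $X_0(Nd)$ has two preimages $c_1,c_2$ in $X_0(Ndp)$, and
$\alpha_pc=c_1+pc_2$, $\beta_pc=pc_1+c_2$. Since $1-p^2\neq0$ in $\Lambda$, Lemma \ref{lem:shift}
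applies with $W=0$.
\end{proof}

\section{Review: The reduction of Shimura curves}\label{sec:review}

Let $\Delta N$ be squarefree, and consider the quaternion algebra over $\Q$ of discriminant
$\Delta$. We call $\Delta$ \emph{even} or \emph{odd} according to its number of prime factors.
If $\Delta$ is even, let $M(\Delta,N)$ be the first cohomology group of the projective Shimura
curve of level $\Gamma_0(N)$. Thus $M(1,N)=H^1(X_0(N))$. If $\Delta$ is odd, let $M(\Delta,N)$ be
the space of $\Lambda$-valued functions on the class set of an Eichler order of level $N$. In both
cases there are degeneracy maps $\alpha_p,\beta_p:M(\Delta,N)\to M(\Delta,Np)$.

For $3\nmid\Delta N$ we put
\[
\Theta(\Delta,N):=M(\Delta,3N)/\alpha_3M(\Delta,N).
\]
Since $\GL_2(\F_3)$ has order prime to $\ell$, this is also the multiplicity space of the Steinberg
representation of $\GL_2(\F_3)$ in the corresponding module with full level $3$.

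\begin{prop}\label{prop:review}
Let $\Delta N$ be squarefree and prime to $3$, and let $q\nmid 6\ell\Delta N$ be a prime.
\begin{enumerate}
\item If $\Delta$ is even, then $\Theta(\Delta,Nq)$ has a filtration with successive quotients
\[
\Theta(\Delta q,N),\qquad \Theta(\Delta,N)^2,\qquad \Theta(\Delta q,N).
\]
\item If $\Delta$ is odd, then there is an exact sequence
\[
0\to\Theta(\Delta,N)^2\to\Theta(\Delta,Nq)\to\Theta(\Delta q,N)\to\Theta(\Delta,Nq)
\to\Theta(\Delta,N)^2\to0
\]
whose first map is $\alpha_q-\beta_q$.
\end{enumerate}
Both statements are compatible with $\alpha_p$ and $\beta_p$ for $p\nmid 3q\Delta N$.
\end{prop}
\begin{proof}
Let $X$ be a projective curve with semistable reduction in characteristic $q$. Let $\mathcal V$ and
$\mathcal E$ be the sets of vertices and edges of the dual graph, with a chosen orientation, and let
$\widetilde X$ be the normalization of the special fibre. The vanishing cycles sequence
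(\cite[XV]{SGA7}) filters $H^1(X)$ with successive quotients
\[
\mathrm{Coker}(\Lambda^{\mathcal V}\to\Lambda^{\mathcal E}),\qquad H^1(\widetilde X),\qquad
\Ker(\Lambda^{\mathcal E}\to\Lambda^{\mathcal V}).
\]
The first of these two maps has kernel $H^0(X)$, and the second has cokernel $H^2(X)$.
Apply this to Shimura curves with full level $3$, and take the Steinberg multiplicity space. This is an
exact operation. It kills $H^0$ and $H^2$ of a smooth Shimura curve, because $\GL_2(\F_3)$ acts on the
components through the determinant.

In case (1), the special fibre consists of two copies of the smooth reduction of the curve without
level at $q$. They cross at the supersingular points, which form the class set of discriminant
$\Delta q$ (\cite{DR}, \cite{Buzzard}).

In case (2), apply the theorem of \v{C}erednik and Drinfeld to the curve of discriminant $\Delta q$
(\cite{BC}, \cite[\S4]{Ribet}). The components are rational and the graph is bipartite. Its vertices
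form two copies of the class set of discriminant $\Delta$ and level $N$, and its edges form the class
set of level $Nq$. The two ends of an edge are given by the degeneracy maps.

These descriptions are equivariant for the action of the adelic group away from $q$. This gives the
final statement.
\end{proof}

\section{A vanishing theorem}\label{sec:vanish}

\begin{lem}\label{lem:forms}
Let $f=\sum a_nx^n$, $x=e^{2\pi i\tau}$, be a newform of weight $2$ on $\Gamma_0(N)$, where $N$ is
squarefree and has no special prime factor. Let $\rho$ be an associated semisimple Galois representation
over $\overline{\F}_\ell$. Then there are infinitely many banal primes $p$ with
$\tr\rho(\mathrm{Frob}_p)\neq\pm(1+p)$.
\end{lem}
\begin{proof}
Suppose first that $\rho$ is reducible. Since $N$ is squarefree, its two characters are unramified
outside $\ell$. Also $f$ is ordinary at $\ell$, so one of them is unramified at $\ell$, with value $a_\ell$ on
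Frobenius. Hence $\rho=1\oplus\chi$, where $\chi$ is the cyclotomic character, and $a_\ell\equiv 1$.
For $p\mid N$, $p\neq\ell$, comparison of traces gives $a_p(1+p)\equiv1+p$, so $a_p\equiv1$.
Let $E_2=-\frac1{24}+\sum\sigma_1(n)x^n$. Since $N>1$, the series
$E=\sum_{d\mid N}\mu(d)\,d\,E_2(d\tau)$ is a modular form of weight $2$. We have just seen that its
nonconstant coefficients are congruent to those of $f$. Its constant term
$-\frac1{24}\prod_{p\mid N}(1-p)$ is an $\ell$-adic unit. Thus $E-f$ is an $\ell$-adic modular form of
weight $2$ which is congruent to a nonzero constant. This forces $2\equiv0\pmod{\ell-1}$
(\cite[\S4.4]{Katz}), a contradiction. So $\rho$ is irreducible.

If the image of $\rho$ had order prime to $\ell$, then $\rho$ would be unramified outside $\ell$ and finite
at $\ell$. It would then arise from a cusp form of weight $2$ and level $1$ (\cite{Ribet}, \cite{KW}), and
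there are none. So the image contains a unipotent element $u\neq1$. The image is generated by its
elements of determinant $\neq\pm1$, since these form the complement of a proper subgroup. One such
element $g$ therefore moves the line $\Ker(u-1)$, which means that $\tr(g(u-1))\neq0$. Then
\[
\tr(gu^k)=\tr(g)+k\,\tr(g(u-1))
\]
takes $\ell$ distinct values, and one of them differs from $\pm(1+\det g)$. As $\det\rho=\chi$, the
Chebotarev density theorem finishes the proof.
\end{proof}

By a \emph{triple} $(\Delta,N,S)$ we mean integers $\Delta,N$, with $\Delta N$ squarefree,
$3\nmid\Delta N$ and $\ell\nmid\Delta$, together with a large set $S$ prime to $\Delta N$. We also write
$\Theta(\Delta,N)$ for the $S$-system $d\mapsto\Theta(\Delta,Nd)$, and similarly for $M$.

\begin{lem}\label{lem:base}
Let $(\Delta,N,S)$ be a triple for which $\Delta N$ has no special prime factor. Then the systems
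$\Theta(\Delta,N)$ and $M(1,N)$ are acyclic.
\end{lem}
\begin{proof}
Let $F$ be either system, with scalars extended to $\overline{\F}_\ell$. Each $F(d)$ is the reduction of a
lattice in a Hecke module of characteristic zero. By the Jacquet--Langlands correspondence, the
eigensystems of this module are those of newforms as in Lemma \ref{lem:forms}. So
$F=\bigoplus_\rho F_\rho$, the sum of the generalized eigenspaces for almost all Hecke operators.

Fix $\rho$, and choose $p\in S$ at which $\rho$ is unramified and
$\tr\rho(\mathrm{Frob}_p)\neq\pm(1+p)$. The composite of
$(\alpha_p,\beta_p):F_\rho(d)^2\to F_\rho(dp)$ with the two trace maps is
\[
\begin{pmatrix}p+1&T_p\\T_p&p+1\end{pmatrix},
\]
which is invertible. No newform of level divisible by $p$ belongs to $\rho$, since it would give
$\tr\rho(\mathrm{Frob}_p)=\pm(1+p)$. Hence $\dim F_\rho(dp)=2\dim F_\rho(d)$, and
$(\alpha_p,\beta_p)$ is bijective. It follows that $C_{S_1}(F_\rho)$ is exact whenever $p\in S_1$. Only
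finitely many $\rho$ occur in a given $C_{S_0}(F)$, so $H^*(C_{S_1}(F))\to H^*(C_{S_0}(F))$ is zero for
suitable $S_1$.
\end{proof}

\begin{thm}\label{thm:vanish}
For every triple $(\Delta,N,S)$, the system $\Theta(\Delta,N)$ is acyclic.
\end{thm}
\begin{proof}
We use induction on the number $k$ of special primes dividing $\Delta N$. The case $k=0$ is
Lemma \ref{lem:base}. Let $k\geq1$ and suppose that the statement fails for $k$. Among all triples with
this value of $k$, choose one with $H^n_S(\Theta(\Delta,N))\neq0$ and with $n$ as small as possible.

We may assume that $\Delta$ is odd. Indeed, suppose that $\Delta$ is even, and let $q$ be a special prime
dividing $\Delta N$. If $q\mid N$, then $\Theta(\Delta,N/q)$ is acyclic by induction, so
Proposition \ref{prop:review} (1) gives $H^n_S(\Theta(\Delta q,N/q))\neq0$. If $q\mid\Delta$, then
$\Theta(\Delta/q,N)$ is acyclic by induction, so Proposition \ref{prop:review} (2) gives
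$H^n_S(\Theta(\Delta/q,Nq))\neq0$. In both cases the new triple has odd discriminant and the same $k$.

Now choose $p\in S$ and put $S'=S\setminus\{p\}$. Proposition \ref{prop:review} (2), applied at $p$,
gives short exact sequences of $S'$-systems
\begin{gather*}
0\to\Theta(\Delta,N)^2\to\Theta(\Delta,Np)\to W\to0,\\
0\to W\to\Theta(\Delta p,N)\to W'\to0,\\
0\to W'\to\Theta(\Delta,Np)\to\Theta(\Delta,N)^2\to0.
\end{gather*}
Since $p$ is banal, every system $\Theta$ which occurs here belongs to a triple with the same $k$. So
its cohomology vanishes in degrees less than $n$. By the third sequence the same holds for $W'$, and by
the second it then holds for $W$. Lemma \ref{lem:shift} gives
$H^n_S(\Theta(\Delta,N))\cong H^{n-1}_{S'}(W)=0$, a contradiction.
\end{proof}

\begin{cor}\label{cor:three}
Let $(1,N,S)$ be a triple.
\begin{enumerate}
\item The restriction $H^*(\Gamma_0(N,S))\to H^*(\Gamma_0(3N,S))$ is an isomorphism.
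\item If $N$ has no special prime factor, then $H^n(\Gamma_0(N,S))$ is $\Lambda$ for $n=0,2$ and is zero
otherwise.
\end{enumerate}
\end{cor}
\begin{proof}
(1) The map $\alpha_3$ is bijective on $H^0(Y_0(Nd))$ and on $H^2(X_0(Nd))$, and it is injective on the
other terms of \eqref{eq:cusps}. Its cokernel on $H^1(Y_0(Nd))$ is therefore acyclic, by
Theorem \ref{thm:vanish} and Lemma \ref{lem:cusps}. Now apply \eqref{eq:ss}.

(2) The constant system $\Lambda$ has cohomology $\Lambda$, in degree $0$. The systems
$H^0(Y_0(Nd))$ and $H^2(X_0(Nd))$ are isomorphic to it, since $p+1$ is a unit in $\Lambda$ for $p\in S$.
By \eqref{eq:cusps} and Lemmas \ref{lem:cusps} and \ref{lem:base}, the system $H^1(Y_0(Nd))$ has
cohomology $\Lambda$, in degree $1$. Apply \eqref{eq:ss} again.
\end{proof}

\section{The Euler class and congruence subgroups}\label{sec:euler}

In this section $(1,N,S)$ is a triple, $q\nmid N$ is a special prime, and $K:=\SL_2(\F_q)$. Let
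$b\in\Lambda K$ be the idempotent of the principal block. The simple modules in this block are the trivial
module and one other, and both are composition factors of $\Lambda[\mathbb P^1(\F_q)]$
(\cite[Chapter 9]{Bonnafe}). We regard $K$-modules as $\Gamma_0(N,S)$-modules by reduction modulo $q$.

\subsection{Diagrams of modular stacks}
For finite $S_0\subset S$, let $\Y_0(N)$ denote the following diagram, indexed by the faces of
$[0,1]^{S_0}$. Its terms are the moduli stacks of elliptic curves with $\Gamma_0(Nd)$-structure, and its
arrows are the degeneracy maps. Over $\Z[1/S_0]$ these arrows are finite \'etale. A sheaf or line bundle
on $\Y_0(N)$ means a compatible system on its terms, and cohomology means that of the total topos. By
section \ref{sec:systems},
\[
H^*(\Y_0(N)_\C,V)=H^*(\Gamma_0(N,S_0),V)
\]
for every finite-dimensional $\Gamma_0(N,S_0)$-module $V$ over $\Lambda$.

The degeneracy maps are given by isogenies. So any construction which is functorial for isogenies of
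degree invertible on the base makes sense on the diagram. For instance, there is a line bundle $\omega$ of
invariant differentials. Over $\C$ it comes from an $\SL_2(\R)$-equivariant line bundle on the upper half
plane. Its Chern class $e\in H^2(\SL_2(\R))$ is the \emph{Euler class}.

The operations on sheaves used below commute with \'etale base change, so they can be performed term by
term. The cohomology of the generic fibre is that of the nearby cycles on the special fibre, although the
curves are not proper. This holds because the compactified models are smooth along the cusps and the
sheaves are tamely ramified there (\cite[Chapter 10]{KM}, \cite[XIII]{SGA7}). All the cohomology groups are
finite-dimensional. \emph{We always pass to the inverse limit over $S_0$}, which preserves exact sequences.

\subsection{Exactness of the Euler class}

\begin{prop}\label{prop:exact}
Let $V$ be a finite-dimensional $\Lambda K$-module in the principal block. Then multiplication by $e$ on
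$H^*(\Gamma_0(N,S),V)$ satisfies $\Ker(e)=\im(e)$.
\end{prop}
\begin{proof}
The matrix $-1$ acts trivially on $V$, and the statement passes to direct summands. Inducing from
$\mathrm{PSL}_2(\F_q)$, we may assume that $V$ is restricted from $\mathrm{PGL}_2(\F_q)$. It then defines a
local system on $\Y_0(N)$ over $\Z_3$, by means of the bases of $E[q]$ modulo scalars.

Put $H:=H^*(\Gamma_0(N,S),V)$. The restriction map
\[
\mathrm{res}:H\to H^*(\Gamma_0(3N,S),V)
\]
is an isomorphism. Indeed, Corollary \ref{cor:three} (1), for the levels $N$ and $Nq$, says this for the
modules $\Lambda$ and $\Lambda[\mathbb P^1(\F_q)]$. The latter has just one nontrivial composition factor.
The five lemma gives the statement for this factor, and then for $V$. As the index is $4$, the
corestriction is also an isomorphism, equal to $4\,\mathrm{res}^{-1}$.

Let $Y$ be the fibre of $\Y_0(N)$ over $\overline{\F}_3$, so that $H=H^*(Y,V)$. Let $j$ and $i$ be the
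inclusions of the ordinary and supersingular loci, and put $D:=H^*(Y,i_*i^*V)$. The fibre of $\Y_0(3N)$ has
two components, which cross at the supersingular points (\cite{DR}). The forgetful map $\pi$ to $Y$ is an
isomorphism on the first, and is purely inseparable of degree $3$ on the second. Let $\Psi$ be the complex
of nearby cycles of $\Lambda$ on $\Y_0(3N)$. Its restriction to the first component is $Rj_*\Lambda$, so
there is an exact triangle
\[
j_!\Lambda\to\pi_*\Psi\to Rj_*\Lambda .
\]
The composite of the pullback $\Lambda\to\pi_*\Psi$ with the second arrow is the natural map. The composite
of the first arrow with the trace $\pi_*\Psi\to\Lambda$ is $3$ times the natural map. By adjunction, both
claims can be checked on the ordinary locus, where they are clear.

Tensor the triangle with $V$, and identify its middle cohomology with $H$. After rescaling by units, we
obtain a long exact sequence
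\[
\cdots\to H^n(Y,j_!j^*V)\xrightarrow{\ f\ }H^n\xrightarrow{\ g\ }H^n(Y,Rj_*j^*V)\to
H^{n+1}(Y,j_!j^*V)\to\cdots
\]
in which $f$ and $g$ are the natural maps. Compare it with the localization sequences which contain the
restriction $i^*:H^n\to D^n$ and the Gysin map $i_*:D^{n-2}(-1)\to H^n$. We find that
$\Ker(i^*)=\im(i_*)$, and that
\begin{equation}\label{eq:frob}
\Ker\bigl(i_*:D^{n-1}(-1)\to H^{n+1}\bigr)\cong\mathrm{Coker}\bigl(i^*:H^n\to D^n\bigr).
\end{equation}

The isomorphism \eqref{eq:frob} commutes with the geometric Frobenius of $\F_9$. A supersingular elliptic
curve has a model over $\F_9$ whose Frobenius endomorphism is the scalar $-3$, and a scalar preserves all our
level structures. So Frobenius acts trivially on $D$, and by $9$ on $D(-1)$. Since $9\neq1$ in $\Lambda$, both
sides of \eqref{eq:frob} vanish. Thus $i_*$ is injective and $i^*$ is surjective.

Finally, the Hasse invariant is a section of $\omega^{2}$ on $Y$ whose divisor is the reduced supersingular
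locus. So $i_*i^*=2e$, and
\[
\Ker(e)=\Ker(i^*)=\im(i_*)=\im(e).\qedhere
\]
\end{proof}

\begin{cor}\label{cor:sphere}
Let $T$ be a set of primes which contains no special prime and all but finitely many banal primes. Then
$H^*(\SL_2(\Z[1/T]))=\Lambda[e]/(e^2)$.
\end{cor}
\begin{proof}
Let $S=T\setminus\{2,3,\ell\}$. By Corollary \ref{cor:three} and Proposition \ref{prop:exact} with
$V=\Lambda$, we have $H^*(\Gamma_0(N,S))=\Lambda[e]/(e^2)$ for every $N$ dividing $6\ell$. Now invert the
remaining primes of $T$ one at a time, using the Mayer--Vietoris sequence of \eqref{eq:amalgam}. At each step
all the restriction maps are isomorphisms.
\end{proof}

\subsection{Classes annihilated by the Euler class}
Let $U\subset K$ be the group of upper unitriangular matrices, and let
$\epsilon:=1-q^{-1}\sum_{u\in U}u$. This is an idempotent of $\Lambda K$.

\begin{prop}\label{prop:kill}
The class $e$ annihilates $H^*(\Gamma_0(N,S),\Lambda K\epsilon)$.
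\end{prop}
\begin{proof}
Work over $\Z_q[\zeta_q]$. Let $\Y(q)$ be the diagram obtained from $\Y_0(N)$ by adding a Drinfeld basis
$(P_1,P_2)$ of $E[q]$ with prescribed Weil pairing, and taking the disjoint union over the primitive $q$-th
roots of unity. It is smooth at the ordinary points (\cite[Chapter 13]{KM}). The group $U$ acts by
$(P_1,P_2)\mapsto(P_1,P_2+aP_1)$. Sending $(P_1,P_2)$ to the subgroup $C$ generated by $P_1$ defines a finite
$U$-invariant map $\pi:\Y(q)\to\Y_0(Nq)$. On the generic fibre put $\mathcal F:=\epsilon\,\pi_*\Lambda$. The group
in the statement is a direct summand of the cohomology of $\mathcal F$. That cohomology is also the cohomology of
the complex of nearby cycles $\Psi\mathcal F=\epsilon\,\pi_*\Psi\Lambda$.

Consider an ordinary point of the special fibre at which $C$ is multiplicative. At every point above it we have
$P_1=0$, so the point is fixed by $U$. The stalk of $\Psi\Lambda$ there is $\Lambda$. Hence $\Psi\mathcal F$
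vanishes at the given point. It is therefore supported on the other closed component $Z$ of the special fibre. On
$Z$, the subgroup $C':=E[q]/C$ of $E/C$ is the kernel of Frobenius.

Let $\mathcal L$ be the Oort--Tate line bundle of $C'$ on $\Y_0(Nq)$. This is the summand of the augmentation ideal
of $C'$ on which $\F_q^\times$ acts by the Teichm\"uller character (\cite{OT}). Where $C'$ is the kernel of
Frobenius, $\mathcal L$ maps isomorphically to the cotangent space of $C'$, which is $\omega_{E/C}$. So
$\mathcal M:=\omega_{E/C}\otimes\mathcal L^{-1}$ is trivial on $Z$, and $c_1(\mathcal M)$ annihilates the
cohomology of $\Psi\mathcal F$.

On the generic fibre the isogeny identifies $\omega_{E/C}$ with $\omega$, and evaluation at the nonzero point $P_2$
of $C'$ trivializes $\pi^*\mathcal L$. So $c_1(\mathcal M)$ acts as $e$ on the cohomology of $\mathcal F$. All these
isomorphisms of line bundles are functorial for isogenies of degree prime to $q$, so they hold on the diagrams.
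\end{proof}

\subsection{The congruence subgroup property}

\begin{thm}\label{thm:csp}
Let $\Sigma$ be a set of primes which contains all but finitely many banal primes and only finitely many special
primes. Let $q\notin\Sigma$ be special, and let $\Gamma(q)$ be the kernel of $\SL_2(\Z[1/\Sigma])\to K$. Then $K$
acts trivially on $bH_n(\Gamma(q))$ for all $n$.
\end{thm}
\begin{proof}
Let $S$ be the set of banal primes $p\geq5$ in $\Sigma$, and let $V=\Lambda Kb\epsilon$. By
Propositions \ref{prop:exact} and \ref{prop:kill}, $H^*(\Gamma_0(N,S),V)=0$ for all squarefree $N$ prime to $3q$ and
to $S$. The same holds for the level $3N$, by the second paragraph of the proof of Proposition \ref{prop:exact}.
Conjugation by a diagonal matrix preserves the isomorphism class of $V$. Applying \eqref{eq:amalgam} to the finitely
many primes in $\Sigma\setminus S$, we get $H^*(\SL_2(\Z[1/\Sigma]),V)=0$. By Shapiro's lemma,
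$\epsilon\, bH^*(\Gamma(q))=0$. So $U$ acts trivially on $bH^*(\Gamma(q))$ and on its dual. The conjugates of $U$
generate $K$.
\end{proof}

\section{The spaces $B_q$ and the Eilenberg--Moore spectral sequence}\label{sec:em}

Let $q$ be special. The group $\SL_2(\Q_q)$ is the amalgam of two maximal compact subgroups along an Iwahori
subgroup. Let $K_q$ and $K_q'$ be the quotients of the two factors which are isomorphic to $\SL_2(\F_q)$. Let
$I_q\cong\F_q^2\rtimes\F_q^\times$ be the image of the Iwahori subgroup in $K_q\times K'_q$. Define $B_q$ to be the
homotopy pushout of
\[
BK_q\longleftarrow BI_q\longrightarrow BK'_q .
\]
The kernel of $I_q\to K'_q$ maps onto a unitriangular subgroup of $K_q$, and vice versa. So $B_q$ is simply
connected, by van Kampen's theorem. We have a map $B\SL_2(\Q_q)\to B_q$, whose restriction to $B\SL_2(\Z_q)$ factors
through $BK_q$. We use it to pull classes back to subgroups of $\SL_2(\Q)$, without change of notation.

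Recall that $H^*(K_q)$ is the free graded-commutative algebra on classes $u$ and $c$, of degrees $3$ and $4$. The
class $c$ is the reduction of a generator of the cyclic group $H^4(K_q,\Z_{(\ell)})$, and $\GL_2(\F_q)$ acts
trivially on that group.

\begin{lem}\label{lem:local}
The ring $R_q:=H^*(B_q)$ contains lifts $u_q,c_q$ of $u,c$, and classes $z_q,t_q$ of the degrees given in the
introduction, with the following properties.
\begin{enumerate}
\item $R_q$ is free over $\Lambda[c_q]$, with basis $1,u_q,z_q,t_q$.
\item All products of two of $u_q,z_q,t_q$, including squares, lie in $(c_q)$.
\item The kernel of $R_q\to H^*(K_q)$ is the ideal $(z_q,t_q)$.
\item $c_q$ is the reduction of a torsion class in $H^4(B_q,\Z_{(\ell)})$ which is invariant under the interchange of
the two factors.
\end{enumerate}
\end{lem}
\begin{proof}
If $q\equiv-1\pmod\ell$, then $I_q$ has order prime to $\ell$, so $R_q=H^*(BK_q\vee BK'_q)$. Take $c_q=c+c'$,
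$u_q=u+u'$, $z_q=c'$ and $t_q=u'$.

If $q\equiv1\pmod\ell$, then $H^*(I_q)=H^*(\F_q^\times)$ is free on classes $a,y$ of degrees $1,2$. Both $H^*(K_q)$ and
$H^*(K_q')$ map isomorphically onto the subring generated by $ay$ and $y^2$. By Mayer--Vietoris, $R_q\to H^*(K_q)$ is
onto, and its kernel is an ideal of square zero. The connecting map $\delta$ identifies this ideal, as a module, with
$H^*(I_q)/H^*(K_q)$. Take any lifts $u_q,c_q$, and put $z_q=\delta a$, $t_q=\delta y$. Then $z_qu_q=0$, and $t_qu_q$ is a
multiple of $\delta(ay^2)$, hence of $c_qz_q$. For (4), note that $H^3(I_q,\Z_{(\ell)})=0$. So $H^4(B_q,\Z_{(\ell)})$
is the diagonal in $H^4(K_q,\Z_{(\ell)})\oplus H^4(K'_q,\Z_{(\ell)})$.
\end{proof}

By an \emph{equivalence} we mean a map which is bijective on homology with coefficients in $\Lambda$. Fibre products of
spaces are homotopy fibre products.

\begin{prop}\label{prop:cartesian}
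Let $\Sigma$ and $q$ be as in Theorem \ref{thm:csp}, and let $X=B\SL_2(\Z[1/\Sigma,1/q])$. Then the map
\[
B\SL_2(\Z[1/\Sigma])\to X\times_{B_q}BK_q
\]
is an equivalence.
\end{prop}
\begin{proof}
We omit the subscript $q$ from the finite groups. Let $X_K,X_I,X_{K'}$ be the classifying spaces of the three groups on
the right of \eqref{eq:amalgam}. For $G\in\{K,I,K'\}$ put $Z_G=X\times_{B_q}BG$. There are compatible maps
$X_G\to Z_G$, and both diagrams have homotopy pushout $X$. So the map
\begin{equation}\label{eq:mv}
H_n(Z_I,X_I)\to H_n(Z_K,X_K)\oplus H_n(Z_{K'},X_{K'})
\end{equation}
is bijective for all $n$.

The $K$-cover of $X_K$ is $B\Gamma(q)$, and that of $Z_K$ is the homotopy fibre $F$ of $X\to B_q$. Let $D$ be the
relative chain complex of these two covers, and define $D'$ in the same way for $K'$. The group $K$ acts trivially on
$H_*(F)$, since $B_q$ is simply connected. By Theorem \ref{thm:csp}, the composition factors of $H_*(bD)$ are then
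trivial. As $K$ is perfect, it acts trivially on $H_*(bD)$. The same holds for $K'$ and $bD'$.

Let $J$ be the image of $I$ in $K$. This is a Borel subgroup, and the kernel of $I\to J$ has order $q$. Since $\Lambda$
and $\Lambda[K/J]$ lie in the principal block,
\[
H_*(Z_K,X_K)=H_*(K,bD),\qquad H_*(Z_I,X_I)=H_*(J,bD),
\]
and similarly for $K'$. Suppose that $bD$ or $bD'$ has homology, and let $n$ be the least degree in which this happens.
Then
\[
H_n(J,bD)=H_n(bD)=H_n(K,bD),
\]
and similarly for $K'$. So each of the two components of \eqref{eq:mv} is bijective in degree $n$. As \eqref{eq:mv} is
itself bijective, all these groups vanish, a contradiction. Hence $H_*(Z_K,X_K)=0$.
\end{proof}

Fix a ring $A$ as in Theorem \ref{thm:main}. Let $\PP$ be the set of special primes which are units in $A$, and let $T$
be the set of the other primes which are units in $A$. For finite $L\subset\PP$ put
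\[
X_L:=B\SL_2(\Z[1/T,1/L]),\qquad H_L:=H^*(X_L).
\]
Thus $H^*(\SL_2(A))=\varprojlim H_L$, and $H_\emptyset=\Lambda[e]/(e^2)$ by Corollary \ref{cor:sphere}.

\begin{cor}\label{cor:h3}
The classes $t_q$, $q\in L$, form a basis of $H^3(X_L)$. In particular, $H^3(\SL_2(\Q))=\prod_q\Lambda t_q$.
\end{cor}
\begin{proof}
We show by induction on $L$ that a basis of $H_L$ in degrees $\leq3$ is given by $1$, $e$, the $t_q$, and those $z_q$
which have degree $2$. Let $L'=L\cup\{q\}$, and let $F$ be the homotopy fibre of $X_{L'}\to B_q$. By
Proposition \ref{prop:cartesian}, $H^1(F)=0$, since $H^1(X_L)=0=H^2(K_q)$. The relative Serre spectral sequence now gives
\[
H^n(X_{L'},X_L)\cong H^n(B_q,BK_q)\qquad(n\leq3).
\]
The group on the right is the degree $n$ part of $(z_q,t_q)$. All the basis elements for $X_L$ extend to $X_{L'}$, so the
sequence of the pair completes the induction.
\end{proof}

Define the graded rings
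\[
R_L:=\bigotimes_{q\in L}R_q\otimes\bigotimes_{q\in\PP\setminus L}H^*(K_q),\qquad \bar R:=R_\emptyset ,
\]
where an infinite tensor product means the direct limit of the finite ones. Then $H_L$ is an $R_L$-algebra. For
$L\subset L'$ there is a restriction map $R_{L'}\to R_L$, compatible with $H_{L'}\to H_L$.

\begin{cor}\label{cor:em}
There is a spectral sequence, natural in $L$,
\[
\Tor_i^{R_L}(H_L,\bar R)^m\Longrightarrow H_\emptyset^{m-i}.
\]
Its differentials lower $i$ by at least $2$ and raise the total degree $m-i$ by $1$. Its edge map
$H_L\otimes_{R_L}\bar R\to H_\emptyset$ is induced by restriction.
\end{cor}
\begin{proof}
An equivalence between spaces over a simply connected base induces an equivalence of homotopy fibres, by the comparison
theorem. So it remains an equivalence after any base change. Applying Proposition \ref{prop:cartesian} to the primes of
$L$ in turn, we see that
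\[
X_\emptyset\to X_L\times_{\prod_{q\in L}B_q}\prod_{q\in L}BK_q
\]
is an equivalence. Take the Eilenberg--Moore spectral sequence of this fibre product (\cite[Chapter 7]{McC}). It
converges, because the base is simply connected and all the spaces have cohomology of finite type. (For $X_L$ this follows
from the Serre spectral sequences of the two fibrations.)

The spectral sequence is that of a two-sided bar construction on cochains, which is natural. Adjoining finitely many
factors $BK_q$, $q\notin L$, to both products does not change its $E_2$-page. This gives the stated form of that page, and
also the maps for $L\subset L'$.
\end{proof}

\section{Special elements and identities in $H^*(\SL_2(\Q))$}\label{sec:ident}

\subsection{The classes $\eta_p$}

\begin{lem}\label{lem:galois}
The groups $H^i(\Z[1/\ell],\mut)$ vanish for $i\leq2$, and the residue maps give an isomorphism
\[
H^1(\Q,\mut)\cong\bigoplus_{p\equiv1\ (\ell)}\mu_\ell(\F_p).
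\]
\end{lem}
\begin{proof}
$H^0$ vanishes because $\ell\geq5$, and $H^2\cong K_2(\Z[1/\ell])/\ell=0$ by \cite{Tate}. Complex conjugation acts trivially on
$\mut$, so the Euler characteristic formula (\cite[VIII.7]{NSW}) gives $H^1=0$. The second statement follows from the
localization sequence.
\end{proof}

This justifies the definition of $\eta_p$ and $\lambda_{pq}$ in the introduction.

\begin{lem}\label{lem:cheb}
Let $L\subset\PP$ be finite. There is a set $L'=L\sqcup\{p(q): q\in L\}\subset\PP$, where the primes $p(q)$ are distinct, such
that for all $q\in L$ and $q'\in L'$
\[
\lambda_{q',p(q)}=0,\qquad\text{and}\qquad \lambda_{p(q),q'}\neq0\iff q'=q.
\]
\end{lem}
\begin{proof}
We choose the primes one at a time. It is then enough to treat a finite set $L_1$ of special primes and an element $q\in L_1$,
and to find infinitely many $p\equiv1\pmod\ell$ which satisfy the two conditions for all $q'\in L_1$.

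The Cartier dual of $\mut$ is $\mu_\ell^{\otimes-1}$. Since $H^1(\Z[1/\ell],\mut)=0$, Poitou--Tate duality
(\cite[VIII.6]{NSW}) provides, for each $q'\in L_1$, a class $\xi_{q'}\in H^1(\Q,\mu_\ell^{\otimes-1})$ which is ramified at $q'$,
trivial at $\ell$ and unramified elsewhere. For $p\equiv 1\pmod \ell$ outside $L_1$, apply the reciprocity law to
$\eta_p\cup\xi_{q'}$. Only $p$ and $q'$ contribute. At each of them a ramified class is paired with an unramified one, in a
perfect pairing of one-dimensional spaces. So $\lambda_{pq'}=0$ if and only if $\xi_{q'}$ is trivial at $p$.

Restrict the classes $\xi_{q'}$, and the classes $\eta_{q'}$ with $q'\equiv1\pmod\ell$, to $\Q(\mu_\ell)$. They become
homomorphisms to $\F_\ell$. Each of the two families is linearly independent, as their ramification shows. They lie in different
eigenspaces for $\mathrm{Gal}(\Q(\mu_\ell)/\Q)$, because $\chi^2\neq\chi^{-1}$. So by the Chebotarev density theorem we can
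prescribe all their values on a Frobenius element above a prime $p\equiv1\pmod\ell$.
\end{proof}

\subsection{The relations}
For a ring $R$ in which $\ell$ is invertible, the second \'etale Chern class gives natural homomorphisms
\[
\kappa_i:H_{4-i}(\SL_2(R))\to H_{4-i}(\SL(R))\to H^i(R,\mut).
\]
Soul\'e \cite{Soule} proved that the induced map $K_3(R,\Z/\ell)\to H^1(R,\mut)$ is bijective when $R$ is a finite field, and
surjective when $R=\Q$.

\begin{prop}\label{prop:relations}
The classes of Lemma \ref{lem:local} can be chosen so that, in $H^*(\SL_2(\Q))$,
\[
e^2=0,\qquad c_q=0,\qquad u_q=\sum_p\lambda_{pq}t_p
\]
for every special prime $q$.
\end{prop}
\begin{proof}
Up to sign, $e^2$ is the second Chern class of the standard representation. This is $\kappa_0$, which takes values in
$H^0(\Q,\mut)=0$.

By Lemma \ref{lem:local} (4), $c_q$ is the Bockstein of a homomorphism
$H_3(\SL_2(\Q),\Z)\to\Q_\ell/\Z_\ell$ which is invariant under conjugation by $\GL_2(\Q)$. The coinvariants of
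$H_3(\SL_2(\Q),\Z[\frac12])$ are $K_3^{\mathrm{ind}}(\Q)[\frac12]\cong\Z/3$ (\cite[Proposition 6.4]{Mirzaii}; see also
\cite{HutQ}). So the homomorphism is zero, and $c_q=0$.

For the last identity we use $\kappa_1$. For $R=\F_q$ it is an isomorphism, because
$H_3(K_q)\cong K_3(\F_q)/\ell$ (\cite[Corollary 3.9]{HutBW}). For $R=\Q$ it is surjective. To see this, note that
$H_3(\SL(\Q),\Z)$ is a quotient of $K_3(\Q)\cong\Z/48$. So $H_3(\SL(\Q))$ is the $\ell$-torsion of $K_2(\Q)$, and
$H_3(\SL_2(\Q))$ maps onto it by Moore's calculation of $H_2(\SL_2(\Q),\Z)$.

By Corollary \ref{cor:h3}, $H_3(\SL_2(\Q))$ has a basis $\{\tau_p\}$ dual to $\{t_p\}$. The element $\tau_p$ comes from the
subring of $\Q$ in which $p$ is the only invertible special prime. So $\kappa_1(\tau_p)$ is unramified at the other special primes.
By Lemma \ref{lem:galois} it is zero if $p\equiv-1\pmod\ell$, and it is a multiple of $\eta_p$ if $p\equiv1\pmod\ell$. This
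multiple is nonzero, since $\kappa_1$ is surjective. Rescale $t_p$ so that $\kappa_1(\tau_p)=\eta_p$.

For $q\neq p$, the value $u_q(\tau_p)$ is the value of $u$ on the image of $\tau_p$ in $H_3(K_q)$. By the naturality of
$\kappa_1$, we can rescale $u_q$ so that $u_q(\tau_p)=\lambda_{pq}$ for all $p\neq q$. Finally, subtract a multiple of $t_q$ from
$u_q$ to make $u_q(\tau_q)=0$. None of these changes affects Lemma \ref{lem:local}.
\end{proof}

\section{The cohomology ring}\label{sec:ring}

For $q\in\PP$ put
\[
r_q:=u_q-\sum_{p\in L}\lambda_{pq}t_p\in R_L .
\]
The assignment $c_q\mapsto c_q$, $u_q\mapsto r_q$ defines a ring homomorphism $\bar R\to R_L$. It is a section of the restriction
map, and it is compatible with change of $L$. By Lemma \ref{lem:local},
\[
R_L\otimes_{\bar R}\Lambda=R_L/(c_q,r_q: q\in\PP)=Q_L .
\]
Proposition \ref{prop:relations} gives compatible maps of $R_L$-algebras
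\[
\phi_L:Q_L[e]/(e^2)\to H_L .
\]
We do not claim that the individual maps $\phi_L$ are bijective. We show that their kernels and cokernels disappear as $L$ grows.

Call an inverse system $(M_L)$ of vector spaces \emph{null} if for each $L$ there is $L'\supset L$ for which $M_{L'}\to M_L$ is
zero. Null systems are closed under subsystems, quotients and extensions. A graded system is null if it is null in each degree.
For a compatible system $M$ of non-negatively graded $R_L$-modules, we write $\Tor_i(M)$ for the system
$\Tor_i^{R_L}(M_L,\bar R)$.

\begin{lem}\label{lem:tor}
$\Tor_0(Q)=\Lambda$, and $\Tor_i(Q)$ is null for $i>0$.
\end{lem}
\begin{proof}
There is a change of rings spectral sequence
\[
\Tor_i^{R_L}\bigl(\Tor_j^{\bar R}(R_L,\Lambda),\bar R\bigr)\Longrightarrow\Tor^{\bar R}_{i+j}(\bar R,\Lambda).
\]
So it suffices to show that $\Tor_j^{\bar R}(R_L,\Lambda)$ is null for $j>0$.

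The ring $R_L$ is free over the subalgebra generated by all the $c_q$ and by the $r_q$ with $q\notin L$. The corresponding quotient
is $R'_L:=\bigotimes_{q\in L}R_q/(c_q)$. Hence
\[
\Tor_j^{\bar R}(R_L,\Lambda)=\Tor_j^{E_L}(R'_L,\Lambda),
\]
where $E_L$ is the exterior algebra on the $r_q$ with $q\in L$.

Take $L'$ as in Lemma \ref{lem:cheb}, and let $p$ run over $L'\setminus L$. Then $r_p=u_p$ in $R'_{L'}$. The transition map is
induced by the map of pairs $(E_{L'},R'_{L'})\to(E_L,R'_L)$ which kills all $r_p$, $z_p$ and $t_p$. It factors through
$(E_L,R'')$, where
\[
R'':=R'_{L'}/(u_p,z_p: p\in L'\setminus L).
\]
This ring is the exterior algebra over $R'_L$ on the classes $t_{p(q)}$, $q\in L$. In it, $r_q$ is the sum of a nonzero multiple of
$t_{p(q)}$ and an element of $R'_L$. So $R''$ is free over $E_L$, and the transition map is zero for $j>0$.
\end{proof}

\begin{lem}\label{lem:nak}
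Suppose that $M$ is null in degrees less than $n$. Then $\Tor_i(M)$ is null in degrees less than $n+2i$, and the surjection
$M^n\to\Tor_0(M)^n$ has null kernel.
\end{lem}
\begin{proof}
We may replace $M$ by its submodule $M^{\geq n}$, since the quotient is null and so has null $\Tor$ groups. The ring $R_L$ is
connected and vanishes in degree $1$. So $\bar R$ has a free resolution whose $i$-th term is generated in degrees $\geq2i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to prove that the kernel $\mathcal K$ and the cokernel $\mathcal C$ of $\phi=(\phi_L)$ are null. Suppose not, and let $n$
be the least degree in which one of them is not null. We calculate modulo null systems.

By Lemma \ref{lem:tor}, the source of $\phi$ has no higher $\Tor$, and its $\Tor_0$ is $\Lambda[e]/(e^2)$. The composite
\[
\Lambda[e]/(e^2)\to\Tor_0(H)\to H_\emptyset
\]
is an isomorphism. It follows that $\Tor_i(\im\,\phi)\cong\Tor_{i-1}(\mathcal K)$ for $i\geq1$, and that
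$\Tor_0(H)\cong H_\emptyset\oplus\Tor_0(\mathcal C)$. So for $i\geq1$ there are exact sequences
\[
\Tor_{i+1}(\mathcal C)\to\Tor_{i-1}(\mathcal K)\to\Tor_i(H)\to\Tor_i(\mathcal C).
\]
Lemma \ref{lem:nak} now gives
\[
\Tor_0(H)^n\cong H_\emptyset^n\oplus\mathcal C^n,\qquad \Tor_1(H)^n\cong\mathcal K^n .
\]
It also shows that, for $i\geq2$, $\Tor_i(H)^m$ vanishes unless $m\geq n+2i-2$. In particular it vanishes in total degrees $m-i<n$.

Consider the spectral sequence of Corollary \ref{cor:em}. No differential leaves $\Tor_0$ or $\Tor_1$. A differential which enters
$\Tor_0(H)^n$ or $\Tor_1(H)^n$ starts from a term with $i\geq2$ and total degree less than $n$. So both of these terms survive to
$E_\infty$. But the edge map is surjective, so $E_\infty$ is concentrated in the column $i=0$ and is equal to $H_\emptyset$.
Therefore $\mathcal C^n$ and $\mathcal K^n$ are both null, a contradiction.
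\end{proof}

\section{Examples and applications}\label{sec:exa}

\subsection{A Hasse principle}
Let $\mathbb A$ be the ring of ad\`eles of $\Q$, and regard $\SL_2(\mathbb A)$ as a discrete group.

\begin{cor}\label{cor:hasse}
For all $n$ and all primes $\ell\geq5$, the map
\[
H_n(\SL_2(\Q),\Z/\ell)\to H_n(\SL_2(\mathbb A),\Z/\ell)
\]
is injective.
\end{cor}
\begin{proof}
Let $x\neq0$ be a homology class, and suppose that it comes from $X_L$. Some cohomology class of $\SL_2(\Q)$ is nonzero on $x$. By
Theorem \ref{thm:main}, its restriction to $X_L$ is a polynomial in $e$ and the classes $z_q,t_q$ with $q\in L$. This polynomial
extends to $\SL_2(\R)\times\prod_{q\in L}\SL_2(\Q_q)$, and hence to $\SL_2(\mathbb A)$.
\end{proof}

\subsection{The local rings of $\Q$}

\begin{cor}
Let $p$ be any prime. For all $n$, the map
\[
H_n(\SL_2(\Z_{(p)}),M)\to H_n(\SL_2(\Q),M)
\]
is injective when $M=\Z/\ell$ with $\ell\geq5$, and is bijective when $M=\Z[\frac1{6(p^2-1)}]$.
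\end{cor}
\begin{proof}
Under the isomorphisms of Theorem \ref{thm:main}, the restriction map on cohomology is the identity if $p$ is not special. If $p$ is
special, it is the surjection which sends $z_p$ and $t_p$ to $0$. The map is bijective on rational homology by \cite{BFG}, and the
second statement follows.
\end{proof}

In particular, $\SL_2(\Z_{(2)})$, $\SL_2(\Z_{(3)})$ and $\SL_2(\Q)$ have the same homology over $\Z[\frac16]$. Here $\Z_{(2)}$ and
$\Z_{(3)}$ are local rings with the small residue fields which motivated \cite{CH}.

\subsection{Small degrees}

\begin{exa}
In degrees $2$ and $3$, Theorem \ref{thm:main} agrees with the results of Moore and Hutchinson. The group $H_2(\SL_2(\Q),\Z/\ell)$
has a basis dual to $e$ and the $z_p$ with $\ell\mid p-1$. The group $H_3(\SL_2(\Q),\Z/\ell)$ has a basis dual to the $t_p$ with
$\ell\mid p^2-1$.
\end{exa}

\begin{exa}
The group $H_4(\SL_2(\Q),\Z/\ell)$ has a basis dual to the classes
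\[
ez_p\quad(p\equiv1),\qquad z_pz_{p'}\quad(p<p',\ p\equiv p'\equiv1),\qquad z_q\quad(q\equiv-1),
\]
where the congruences are modulo $\ell$. The numbers $\lambda_{pq}$ first enter in degree $5$, through the relations
$z_q\sum_p\lambda_{pq}t_p=0$ for $q\equiv1\pmod\ell$.
\end{exa}

\begin{exa}
The space $H_n(\SL_2(\Q),\Z/\ell)$ is infinite-dimensional for every $n\geq2$. Indeed, set $t_p=0$ for all $p\equiv1\pmod\ell$. The
only remaining relations are $z_q^2=z_qt_q=0$. So the monomials $z_{p_1}\cdots z_{p_k}$ and $z_{p_1}\cdots z_{p_k}t_q$, with
$p_1<\cdots<p_k$ congruent to $1$ and $q$ congruent to $-1$, are linearly independent.
\end{exa}

\end{document}
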